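# Uniqueness of equilibrium states for non-hyperbolic toral automorphisms

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An *equilibrium state* of a potential $\varphi$ is an invariant probability maximizing $h_\mu(f)+\int\varphi\,d\mu$. The maximum is the pressure $P(\varphi)$. For a hyperbolic toral automorphism, every Hölder potential has exactly one equilibrium state (Sinai, Ruelle, Bowen).

An automorphism $A\in GL_d(\mathbb Z)$ of $\mathbb T^d$ is ergodic when no eigenvalue is a root of unity. It can still have eigenvalues of modulus one, as the companion matrix of $x^4-x^3-x^2-x+1$ does. Such maps are not expansive and have neither specification nor Markov partitions [L]. **Does uniqueness of equilibrium states survive for them?**

### Previous results

- Berg [Be] proved uniqueness for $\varphi=0$.
- Climenhaga–Pesin–Zelerowicz [CPZ] treat partially hyperbolic maps with non-expanding centre, for potentials with the Bowen property along centre-stable leaves.
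- Carrasco–Rodriguez-Hertz [CR1] treat centre isometries with potentials constant along the centre. Spatzier–Visscher [SV] treat certain frame flows with potentials constant on fibres.
- The methods of Climenhaga–Thompson and Buzzi–Crovisier–Sarig require almost expansivity or hyperbolic measures. Here every invariant measure fails both requirements.

For a non-hyperbolic ergodic $A$, the centre conditions above force $\varphi(0)$ to equal the average of $\varphi$ on each invariant ellipse in the centre space. They therefore exclude an open dense set of potentials. Convexity gives uniqueness for generic potentials, but cannot rule out phase transitions. To my knowledge, uniqueness was not known on any open set of smooth potentials, even on $\mathbb T^4$. This account of the literature is from memory.

### New results

**Theorem A.** *Let $A$ be an ergodic automorphism of $\mathbb T^d$ with exactly two eigenvalues of modulus one, counted with multiplicity. Let $\varphi\in C^{1+\beta}$, where $0<\beta<1$.*

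1. *The potential $\varphi$ has exactly one equilibrium state $\mu$.*
2. *For every $\alpha\in(0,1]$ and $K\ge1$ there is $C$ such that, for all $\alpha$-Hölder $g,h$ and $n\geq1$,*
$$|\mu(g\cdot h\circ A^n)-\mu(g)\mu(h)|\le Cn^{-K}\|g\|_\alpha\|h\|_\alpha .$$
3. *For every $\psi\in C^{1+\beta}$, the function $t\mapsto P(\varphi+t\psi)$ is $C^\infty$ on $\mathbb R$.*

There is no smallness assumption. The centre of an ergodic automorphism has even dimension at most $d-2$. Together with the hyperbolic case, **Theorem A settles the problem for all $C^{1+\beta}$ potentials and all ergodic automorphisms in dimension $d\le5$.**

The second theorem allows any centre. Let $X=G/\Gamma$, where $G$ is a connected Lie group and $\Gamma$ a cocompact lattice. Give $X$ its Haar probability $dx$ and the metric induced by a right-invariant Riemannian metric. A Haar-preserving diffeomorphism $f$ is *affine* if $f(gx)=\Phi(g)f(x)$ for an automorphism $\Phi$ of $G$. It is *exponentially mixing* if, for some $r,C,c>0$,
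$$\Big|\int F\cdot H\circ f^n-\int F\int H\Big|\le Ce^{-cn}\|F\|_{C^r}\|H\|_{C^r}.\tag{1}$$

**Theorem B.** *If $f$ is affine and exponentially mixing, there is $\delta>0$ such that, for every $\alpha\in(0,1]$, each $\alpha$-Hölder potential with $\max\varphi-\min\varphi<\delta\alpha$ has exactly one equilibrium state.*

Property (1) holds for all ergodic automorphisms of tori [L] and compact nilmanifolds [GS]. It also holds for translations by $\exp Y$ when $G$ is simple with finite centre and $\operatorname{ad}Y\neq0$ is diagonalizable over $\mathbb R$ [KM]. This includes time-one maps of frame flows of closed oriented hyperbolic manifolds.

I do not settle the case of merely Hölder potentials with large oscillation, or of large smooth potentials when the centre has dimension at least four.

### Method

The key idea comes from the source paper [CR2], which builds on work of Marcus. One averages $h\circ f^n$ over weighted unstable leaves. Later averages are convex combinations of earlier ones, so their ranges are nested. A lower bound on the coefficients then forces convergence to a constant.

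The equicontinuity argument of [CR2] fails here, because weights on nearby leaves drift apart along the centre. I therefore stop the weights at a horizon $N$ and allow the lower bound to be a small negative power of $N$.

For large potentials, this bound comes from joining any two unstable leaves at cost $o(\log N)$. To exploit the joining, I compare translations by $w$ and $-w$, as in Pfister's proof of the Mermin–Wagner theorem. Removing a common part of two densities is Doeblin's coupling method, used in dynamics by Young and Dolgopyat.

## 2. A criterion for uniqueness

Write $S_n\varphi=\sum_{j<n}\varphi\circ f^j$ and $I_n(\varphi)=\int e^{S_n\varphi}dx$.

**Lemma 1.** *Let $f$ be affine and $\varphi$ continuous.*

*(a) $P(\varphi)-P(0)=\lim_n\frac1n\log I_n(\varphi)$.*

*(b) If $t\mapsto P(\varphi+t\psi)$ is differentiable at $0$ for every smooth $\psi$, then $\varphi$ has exactly one equilibrium state $\mu$, and the derivative is $\mu(\psi)$.*

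*Proof.* (a) For small $r$, the Bowen $(n,r)$-ball at $x$ is $\{gx:d(\Phi^jg,1)<r,\ 0\le j<n\}$. Its volume $v_n(r)$ is independent of $x$. Let $\Lambda_n(\varphi,r)$ be the supremum of $\sum_Ee^{S_n\varphi}$ over $(n,r)$-separated sets $E$, and let $\omega$ be the modulus of continuity of $\varphi$. Packing and covering give
$$e^{-n\omega(r)}v_n(r/2)\Lambda_n(\varphi,r)\le I_n(\varphi)\le e^{n\omega(r)}v_n(r)\Lambda_n(\varphi,r).$$
Taking $\varphi=0$ gives $\Lambda_n(0,r)^{-1}\le v_n(r)\le\Lambda_n(0,2r)^{-1}$. Now use that both the upper and the lower exponential growth rate of $\Lambda_n(\varphi,r)$ tend to $P(\varphi)$ as $r\to0$ [W, Ch. 9].

(b) Equilibrium states exist, because entropy is upper semicontinuous for $C^\infty$ maps of compact manifolds [N]. Any equilibrium state $\mu$ satisfies $P(\varphi+t\psi)\ge P(\varphi)+t\mu(\psi)$ for all $t$. So the derivative determines $\mu(\psi)$. ∎

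## 3. Joining unstable leaves at sublogarithmic cost

In Sections 3–5, $A$ is as in Theorem A and $p=1+\beta$. Write $\mathbb R^d=E^u\oplus E^c\oplus E^s$ and $E^{cs}=E^c\oplus E^s$. Superscripts denote components.

Choose $\mathbf e\in\mathbb Z^d$ with $\mathbf e^c\ne0$. Identify $E^c$ with $\mathbb C$ so that $\mathbf e^c=1$ and $A$ acts as multiplication by $\lambda$, with $|\lambda|=1$. Extend the modulus to a Euclidean norm for which the splitting is orthogonal and
$$\|A|_{E^s}\|,\ \|A^{-1}|_{E^u}\|\le\theta<1.$$
For $w\in\mathbb T^d$, let $\|w\|$ be its distance to $0$.

**Proposition 2.** *Let $B\ge1$ and $\varepsilon>0$. For every large $N$ there is an integer $L\le\sqrt N$ with the following property. For each $y\in\mathbb T^d$ there is $u_0\in E^u$, $|u_0|\le2$, such that $w=y+u_0$ satisfies*
$$A^Lw\equiv v\pmod{\mathbb Z^d}\quad\text{for some }v\in E^{cs},\ |v|\le N^{-B},$$
$$\sum_{j=0}^{2N}\|A^jw\|^p\le\varepsilon\log N .$$

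We use three arithmetic facts.

- **Dirichlet.** For $T\ge1$ there is $1\le n\le T$ with $|\arg\lambda^n|\le2\pi/T$.
- **Baker–Feldman** [Ba, Thm 3.1]. Since $\lambda$ is algebraic and not a root of unity, there are $c,b>0$ with $|\lambda^n-1|\ge cn^{-b}$ for all $n\ge1$.
- **Katznelson** [Ka, Lemma 3]. Suppose an integer matrix preserves a splitting $\mathbb R^d=V\oplus V'$, its two restrictions have disjoint spectra, and $V\cap\mathbb Z^d=\{0\}$. Then $\operatorname{dist}(\nu,V)\ge c|\nu|^{-d}$ for all nonzero $\nu\in\mathbb Z^d$.

### 3.1 Joining in logarithmic time

**Lemma 3.** *There is $C_0>0$ such that, for $0<s\le1/2$, $L_1=\lceil C_0\log(1/s)\rceil$ and $y\in\mathbb T^d$, there are $u_1\in E^u$ and $v_1\in E^{cs}$ with*
$$|u_1|\le1,\qquad |v_1|\le s,\qquad A^{L_1}(y+u_1)\equiv v_1.$$

*Proof.* The annihilator $V$ of $E^u$ is the centre-stable space of $A^{\mathsf T}$. It contains no nonzero integer vector. Otherwise its integer vectors would span a rational invariant subspace with all eigenvalues of modulus at most one, and Kronecker's theorem would give a root of unity. Katznelson's lemma thus gives $\|\nu|_{E^u}\|\ge c|\nu|^{-d}$.

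Let $\chi$ be a smooth probability density on the unit ball of $E^u$. Let $b_s$ be a probability density on the $s$-ball of $\mathbb T^d$, obtained by rescaling a fixed smooth bump. Fourier expansion gives, uniformly in $x$,
$$\Big|\int b_s(x+Ru)\chi(u)\,du-1\Big|\le \frac CR\sum_{\nu\ne0}|\hat b_s(\nu)||\nu|^d\le \frac{C'}{Rs^{2d}}.$$
Take $R=2C's^{-2d}$ and $x=A^{L_1}y$. The integral is positive, so $x+u'\equiv v'$ for some $u'\in E^u$ with $|u'|\le R$ and some $|v'|\le s$. Put $v_1=(v')^{cs}$ and $u_1=A^{-L_1}(u'-(v')^u)$. If $C_0$ is large, then $|u_1|\le1$. ∎

### 3.2 Cheap small displacements

A *path* of length $\ell$ is a sequence $c=(c_0,\dots,c_\ell)$ in $\mathbb C$ with $c_{j+1}-\lambda c_j\in\mathbb Z$. Put $\|c\|_p^p=\sum_{j=0}^{\ell}|c_j|^p$.

A *pulse* is a path with $c_0=0$ and $c_\ell\ne0$. Its *size* is $|c_\ell|$. When adding shifted pulses, we extend each by $c_j=0$ for $j<0$ and $c_j=\lambda^{j-\ell}c_\ell$ for $j>\ell$. This preserves the path condition.

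**Lemma 4.** *There are pulses $M_i$, $i\ge1$, with sizes $s_i\downarrow0$ and lengths $\ell_i\le s_i^{-p}$, such that for some constant $C_1$,*
$$s_{i+1}\ge s_i^{C_1},\qquad \|M_i\|_p^p=o(\log(1/s_i)).$$

*Proof.* Start with $M_0=(0,1)$ and a large number $T_0$. For $i\ge1$ put $T_i=s_i^{-p}$. Let $n_i\in[1,T_i]$ minimize $|\lambda^n-1|$, and call the minimum $\delta_i$. Thus $0<\delta_i\le2\pi/T_i$.

Put $m_i=n_i$ if $n_i\ge\ell_i$, and $m_i=2n_i$ otherwise. Define
$$M_{i+1}(j)=M_i(j)-M_i(j-m_i),\qquad 0\le j\le\ell_{i+1}:=\ell_i+m_i .$$
This is a pulse of size
$$s_{i+1}=s_i|\lambda^{m_i}-1|\le2\delta_is_i.\tag{2}$$
Since $p>1$ and $T_0$ is large, induction gives $s_i\le1$ and
$$T_{i+1}\ge(2\delta_i)^{-p}>6\pi/\delta_i\ge3T_i.$$
Hence $\delta_{i+1}<\delta_i$, which forces $n_{i+1}>T_i$.

We claim that $m_i\ge\ell_i$ and $\ell_{i+1}\le2T_i$. This is clear for $i=0$. If it holds for $i$, then $\ell_{i+1}<2n_{i+1}$, so $m_{i+1}\ge\ell_{i+1}$. Also
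$$\ell_{i+2}\le\max(2n_{i+1},3\ell_{i+1})\le2T_{i+1}.$$
This proves the claim, and gives $\ell_i\le T_i$ for $i\geq1$.

Because $m_i\ge\ell_i$, the pulse $M_{i+1}$ is the sum of two disjointly supported signed copies of $M_i$ and a sequence of $m_i$ terms of modulus $s_i$. So for $i\ge1$,
$$\|M_{i+1}\|_p\le2^{1/p}\|M_i\|_p+s_i(2T_i)^{1/p}\le2^{1/p}\|M_i\|_p+2.$$
Therefore $\|M_i\|_p^p=O(2^i)$.

On the other hand, (2) gives $s_{i+1}\le4\pi s_i^{1+p}$. Since $1+p>2$ and $s_i\to0$, we get $2^i=o(\log(1/s_i))$. Finally, Baker–Feldman gives $s_{i+1}\ge cs_i(2T_i)^{-b}\ge s_i^{C_1}$. ∎

### 3.3 Aiming with boundedly many pulses

**Lemma 5.** *There is $\kappa>0$ such that the following holds for all large $T$ and all integers $D\ge1$. Every $\zeta\in\mathbb C$ with $|\zeta|\le1$ lies within $(3T^{-\kappa})^D$ of a sum of at most $2^{D+1}$ powers $\lambda^n$, with $0\le n\le DT$ and repetitions allowed.*

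*Proof.* Given $Q\geq1$, choose $n\le Q$ with $cQ^{-b}\le|\arg\lambda^n|\le2\pi/Q$. The first $O(Q^b)$ powers of $\lambda^n$ are $2\pi/Q$-dense in the circle.

Put $\kappa=1/(b+2)$ and $\eta=T^{-\kappa}$. For large $T$, it follows that $\{\lambda^n:0\le n\le T\}$ is $\eta/2$-dense in the circle. Every number of modulus at most $2$ is a sum of two unit numbers. It is therefore within $\eta$ of
$$\mathcal D=\{\lambda^n+\lambda^{n'}:0\le n,n'\le T\}.$$
Choose $\tau\in\mathcal D$ with $\eta\le|\tau|\le3\eta$. Each $\zeta$ in the unit disc can be written $\sigma+\tau\zeta'$, with $\sigma\in\mathcal D$ and $|\zeta'|\le1$. Iterating gives $|\zeta-\sum_{j<D}\sigma_j\tau^j|\le(3\eta)^D$ with $\sigma_j\in\mathcal D$. Expand the sum. ∎

### 3.4 Proof of Proposition 2

Fix a small $\gamma\in(0,1/8]$. Let $M$ be the last pulse of Lemma 4 whose size $s$ is at least $N^{-\gamma}$. Let $\ell$ be its length and put $T=s^{-p}$. For large $N$,
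$$s\le N^{-\gamma/C_1},\qquad \ell\le T\le N^{1/4},\qquad\|M\|_p^p=o(\log N).$$
Fix $D$, independent of $N$, so that $(3T^{-\kappa})^D\le N^{-B}/2$ for large $N$.

Apply Lemma 3 to $y$ and $s$. Put $z=v_1^c$ and $L_2=\ell+\lceil DT\rceil$. Use Lemma 5 to approximate $-\lambda^{L_2}z/M(\ell)$ by a sum $\sum_\nu\lambda^{n_\nu}$. The path
$$c_j=\lambda^jz+\sum_\nu M(j-L_2+\ell+n_\nu),\qquad0\le j\le L_2,$$
then satisfies $c_0=z$ and $|c_{L_2}|\le N^{-B}/2$. Moreover,
$$\|c\|_p\le2^{D+1}\|M\|_p+(2^{D+1}+1)\,s\,(L_2+1)^{1/p}=o\big((\log N)^{1/p}\big).$$

We now lift this path to $\mathbb R^d$. The integers $q_j=c_{j+1}-\lambda c_j$, $0\le j<L_2$, satisfy $\|q\|_p\le2\|c\|_p$. Define $w_j$ by
$$w_j^c=c_j,\qquad w_j^s=A^jv_1^s+\sum_{i<j}q_iA^{j-1-i}\mathbf e^s,\qquad w_j^u=-\sum_{i\ge j}q_iA^{j-1-i}\mathbf e^u .$$
Then $w_{j+1}=Aw_j+q_j\mathbf e$, $w_0^{cs}=v_1$ and $w_{L_2}^u=0$. Young's convolution inequality gives $\sum_{j\le L_2}|w_j|^p=o(\log N)$.

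Put $u_0=u_1+A^{-L_1}w_0^u$ and $w=y+u_0$. Since $L_1$ is at least a fixed positive multiple of $\log N$, we have $|u_0|\le2$ for large $N$. Also $A^{L_1+j}w\equiv w_j$ for $0\le j\le L_2$.

After time $L_1+L_2$, the centre component keeps its modulus and the stable component decays geometrically. So the first assertion holds with
$$L=L_1+L_2+\lceil(\log N)^2\rceil\le\sqrt N.$$
In the sum $\sum_{j\le 2N}\|A^jw\|^p$, the times $j\ge L_1$ contribute $o(\log N)$. The times $j<L_1$ contribute at most $C(\gamma\log N+1)$, with $C$ independent of $\gamma$. All estimates are uniform in $y$. Choosing $\gamma$ with $C\gamma<\varepsilon/2$ finishes the proof. ∎

## 4. Marcus operators with a finite horizon

Fix $\alpha\in(0,1]$ and $K\ge1$. Write $\|h\|_\alpha=\sup|h|+[h]_\alpha$, where $[h]_\alpha$ is the Hölder constant. Constants in this section and the next depend on $\varphi$ only through an upper bound for $\|\varphi\|_{C^{1+\beta}}$.

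Let $\mathcal C_b$ be the set of integrable functions $\rho:E^u\to(0,\infty)$ such that
$$\rho(u)\le e^{b|u-u'|^\alpha}\rho(u')\quad\text{for all }u,u'.$$
It is closed under positive scaling, translations, minima, and convolution with positive integrable functions. Moreover,
$$\rho,\sigma\in\mathcal C_b,\quad\sigma\le\rho/2\quad\Longrightarrow\quad\rho-\sigma\in\mathcal C_{3b}.\tag{3}$$
Indeed, put $t=b|u-u'|^\alpha$. Since $e^{3t}-e^{-t}\le2(e^{3t}-e^t)$, we have
$$(\rho-\sigma)(u)\le e^t\rho(u')-e^{-t}\sigma(u')\le e^{3t}(\rho-\sigma)(u').$$

Choose $a\ge1$ with $\theta^\alpha[\varphi]_\alpha/(1-\theta^\alpha)\le a/4$. A *pair* is $\xi=(x,\rho)\in\mathbb T^d\times\mathcal C_{3a}$. Its weighted image is
$$\mathcal T\xi=(Ax,\rho'),\qquad \rho'(u)=\frac{\rho(A^{-1}u)\,e^{\varphi(x+A^{-1}u)}}{|\det A|_{E^u}|}.$$
This sends $\mathcal C_b$ into $\mathcal C_{\theta^\alpha(b+[\varphi]_\alpha)}$. So $\mathcal T$ preserves $\mathcal C_b$ for $b\ge a/4$, and a fixed power $\mathcal T^{j_0}$ sends $\mathcal C_{3a}$ into $\mathcal C_{a/2}$.

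Define
$$Z_n(\xi)=\int_{E^u}\rho(u)e^{S_n\varphi(x+u)}du,$$
$$R_{n,m}h(\xi)=\frac1{Z_{n+m}(\xi)}\int_{E^u} h(A^n(x+u))\,\rho(u)e^{S_{n+m}\varphi(x+u)}du.$$
A change of variables gives
$$R_{n+1,m}h=R_{n,m}h\circ\mathcal T.\tag{4}$$
Let $k(u)=e^{-a|u|^\alpha}\in\mathcal C_a$. Call the pairs $(x,k)$ *standard*, and abbreviate $Z_n(x)=Z_n(x,k)$.

**Proposition 6.** *For $N\ge1$ and $0\le m\le N$, the oscillation of $R_{N,m}h$ over all pairs is at most $CN^{-K-1}\|h\|_\alpha$.*

*Proof.* We may assume that $N$ is large and $\|h\|_\alpha\le1$. Let $\Delta_n$ be the oscillation of $R_{n,m}h$ over all pairs, and $\Delta_n^{\rm st}$ its oscillation over standard pairs. By (4), $\Delta_n$ is nonincreasing.

**Step 1: comparing partition functions.** Taylor's formula gives
$$|\varphi(z+w)+\varphi(z-w)-2\varphi(z)|\le C\|w\|^p.$$
Apply Proposition 2 with $B=(K+3)/\alpha$ and sufficiently small $\varepsilon$. Every $w$ it provides satisfies
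$$e^{2S_n\varphi(z)}\le N^{1/10}e^{S_n\varphi(z+w)}e^{S_n\varphi(z-w)}\qquad(z\in\mathbb T^d,\ n\le2N).\tag{5}$$
Let $x_*$ maximize the continuous function $Z_n$ on $\mathbb T^d$. By (5) and Cauchy–Schwarz,
$$Z_n(x_*)^2\le N^{1/10}Z_n(x_*+w)Z_n(x_*-w),$$
so $Z_n(x_*)\le N^{1/10}Z_n(x_*+w)$. Given $x$, take $w=x-x_*+u_0$. Since $|u_0|\le2$, translation by $u_0$ changes $k$ by a factor of at most $e^{2a}$. Therefore
$$\max_x Z_n(x)\le CN^{1/10}\min_x Z_n(x)\qquad(n\le2N).\tag{6}$$

**Step 2: any two weighted leaves overlap.** Let $n+L\le N$ and put $r=L+n+m$. Given $x,x'$, take $w=x'-x+u_0$ from Proposition 2, and put $k'=k(\cdot+u_0)$. The pairs $(x',k)$ and $(x+w,k')$ define the same integrals. Consider the probability densities
$$f_0(u)=\frac{k(u)e^{S_r\varphi(x+u)}}{Z_r(x)},\qquad f_1(u)=\frac{k'(u)e^{S_r\varphi(x+w+u)}}{Z_r(x')}.$$
By (5) and (6),
$$\int\frac{f_0^2}{f_1}\le CN^{1/10}\,\frac{Z_r(x-w)Z_r(x')}{Z_r(x)^2}\le CN^{3/10}.$$
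Cauchy–Schwarz gives $1\le\big(\int\min(f_0,f_1)\big)\big(1+\int f_0^2/f_1\big)$. Hence
$$\int\min(f_0,f_1)\ge cN^{-3/10}.\tag{7}$$

**Step 3: removing the common part.** With $z=A^Lx$ and $v$ as in Proposition 2, write
$$\mathcal T^L\big(x,k/Z_r(x)\big)=(z,\rho_0),\qquad\mathcal T^L\big(x+w,k'/Z_r(x')\big)=(z+v,\rho_1).$$
Both densities lie in $\mathcal C_a$. For $i=0,1$ put
$$W_i(u)=e^{S_{n+m}\varphi(z+iv+u)},\qquad h_i(u)=h(A^n(z+iv+u)).$$
Since $|A^jv|\le N^{-B}$ for all $j\ge0$, both $W_1/W_0-1$ and $h_1-h_0$ are uniformly $O(N^{-K-2})$.

The probability $\rho_iW_i\,du$ is the image of $f_i\,du$ under $A^L$. Put $\sigma=\frac12\min(\rho_0,\rho_1)$ and $t_i=\int\sigma W_i$. Then $t_0\ge cN^{-3/10}$ by (7), and $t_1-t_0=O(N^{-K-2})$.

By (3), $(z+iv,\rho_i-\sigma)$ is a pair. The values of $R_{n+L,m}h$ at $(x,k)$ and $(x',k)$ are, for $i=0$ and $i=1$ respectively,
$$\int\sigma W_ih_i+(1-t_i)\,R_{n,m}h(z+iv,\rho_i-\sigma).$$
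Subtracting these two values yields
$$\Delta^{\rm st}_{n+L}\le(1-cN^{-3/10})\Delta_n+CN^{-K-2}.\tag{8}$$

**Step 4: arbitrary pairs.** After $j_0$ steps, any pair becomes $(x,\rho)$ with $\rho\in\mathcal C_{a/2}$. For such $\rho$,
$$\int e^{-3a|u|^\alpha/2}du\le\frac{\rho*k}{\rho}\le\int e^{-a|u|^\alpha/2}du.$$
So a fixed multiple $\sigma$ of $\rho*k$ satisfies $c_0\rho\le\sigma\le\rho/2$, with $c_0>0$ fixed.

The value of $R_{n+L,m}h$ at $(x,\rho)$ is a convex combination of its values at the pairs $(x,\sigma)$ and $(x,\rho-\sigma)$. The first has weight at least $c_0$. By Fubini, it is an average of values at standard pairs. Bounding suprema and infima, and then using (8), we get
$$\Delta_{n+L+j_0}\le c_0\Delta^{\rm st}_{n+L}+(1-c_0)\Delta_{n+L}\le(1-c'N^{-3/10})\Delta_n+CN^{-K-2}.$$
We can iterate this $\lfloor N/(L+j_0)\rfloor\ge\sqrt N/2$ times, starting from $\Delta_0\le2$. Thus
$$\Delta_N\le2e^{-c'N^{1/5}/2}+CN^{-K-1}.\qquad∎$$

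## 5. Proof of Theorem A

**The limit measure.** Call a pair *regular* if its density lies in $\mathcal C_{2a}$. The map $\mathcal T$ preserves regular pairs.

Suppose $1\le g\le3$ and $[g]_\alpha\le1$. If $\xi=(x,\rho)$ is regular, then $g\xi:=(x,g(x+\cdot)\rho)$ is a pair. We have $R_{0,m}g(\xi)=Z_m(g\xi)/Z_m(\xi)$ and $Z_{m+1}/Z_m=R_{m,0}(e^\varphi)$. So Proposition 6 gives
$$\frac{R_{0,m+1}g(\xi)}{R_{0,m}g(\xi)}=\frac{R_{m,0}(e^\varphi)(g\xi)}{R_{m,0}(e^\varphi)(\xi)}=1+O(m^{-K-1}).$$

By linearity and (4), the limit $R_nh=\lim_mR_{n,m}h$ exists on regular pairs for every $\alpha$-Hölder $h$. The error is $O((1+m)^{-K}\|h\|_\alpha)$, uniformly in $n$.

The ranges of $R_nh$ are nested, by (4). Comparing with $R_{n,n}h$ and using Proposition 6 shows that their diameters are $O(n^{-K}\|h\|_\alpha)$. So there is a number $\mu(h)$ such that, for every regular $\xi$,
$$|R_{n,m}h(\xi)-\mu(h)|\le C\|h\|_\alpha\big((1+n)^{-K}+(1+m)^{-K}\big).\tag{9}$$
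The functional $\mu$ is linear, positive and normalized, so it defines a probability measure. It is invariant because $R_{n,m+1}(h\circ A)=R_{n+1,m}h$.

**Part 1.** Let $\psi\in C^{1+\beta}$. Use a superscript $t$ for the potential $\varphi+t\psi$, with $t$ in a compact interval. The number $a$ and all constants can be chosen independently of $t$.

Since $\int Z^t_n(x)\,dx=I_n(\varphi+t\psi)\int k$, Lemma 1(a) and (6) give
$$\tfrac1n\log Z_n^t(0)\longrightarrow P(\varphi+t\psi)-P(0).$$
By (9),
$$\frac d{dt}\,\frac1n\log Z_n^t(0)=\frac1n\sum_{j<n}R^t_{j,n-j}\psi(0,k)\longrightarrow\mu^t(\psi)$$
uniformly in $t$. Hence $P(\varphi+t\psi)$ is $C^1$, with derivative $\mu^t(\psi)$. By Lemma 1(b), $\mu$ is the unique equilibrium state. In particular, it does not depend on $\alpha$, $K$ or $a$.

**Part 2.** By linearity it suffices to treat $g$ as above. For $\xi=(0,k)$, the pair $g\mathcal T^j\xi$ is regular, and
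$$R_{j,n+m}(g\cdot h\circ A^n)(\xi)=R_{j,n+m}g(\xi)\cdot R_{n,m}h(g\mathcal T^j\xi).$$
Let $j,m\to\infty$ and apply (9).

**Part 3.** Put $F_n(t)=R^t_{n,n}\psi(0,k)$ and $G_n=F_{n+1}-F_n$. On a compact interval, (9) gives $\|G_n\|_{C^0}=O(n^{-K})$ for every $K$. Each differentiation of the normalized integral $F_n$ introduces a factor $S_{2n}\psi=O(n)$, so $\|G_n\|_{C^j}=O(n^j)$. Interpolation gives
$$\|G_n\|_{C^j}\le C\|G_n\|_{C^0}^{1/2}\|G_n\|_{C^{2j}}^{1/2}=O(n^{j-K/2}).$$
This is summable for large $K$. So $F_n$ converges in every $C^j$ to $\mu^t(\psi)$, which is the derivative of the pressure. ∎

## 6. Proof of Theorem B

We use the same contraction of nested ranges. This time the common part comes from switching off the potential on a block of logarithmic length.

Split the Lie algebra as $\mathfrak g^u\oplus\mathfrak g^c\oplus\mathfrak g^s$, according to the moduli of the eigenvalues of $d\Phi$.

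**Lemma 7.** *Let $\eta$ be small and let $F,H$ be positive continuous functions. Suppose $\log F$ changes by at most $\varepsilon$ under $x\mapsto\exp(Y)x$ whenever $Y\in\mathfrak g^{cu}$ and $|Y|\le\eta$. Suppose the same for $\log H$ and $\mathfrak g^{cs}$. Then, for $n\geq0$ and with constants depending only on $f$,*
$$\int F\cdot H\circ f^n=e^{O(\varepsilon)}\big(1+O(\eta^{-C_2}e^{-cn})\big)\int F\int H.$$

*Proof.* Let $g,g'$ lie within $c_0\eta$ of the identity. By the inverse function theorem, we can factor
$$g=g_{cu}g_s,\qquad g'=g'_{cs}g'_u,\qquad \Phi^{-n}(g'_u)\,g_s^{-1}=b_sb_{cu}.$$
Here each factor is the exponential of a vector of length $O(c_0\eta)$ in the indicated subspace. The same is true of $\Phi^n(b_s)$. Fix $c_0$ so that all these lengths are at most $\eta$.

Write $\approx$ for equality up to a factor in $[e^{-2\varepsilon},e^{2\varepsilon}]$. Substituting $z=b_{cu}g_sx$ gives
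$$\begin{aligned}\int F(gx)H(g'f^nx)\,dx&\approx\int F(g_sx)H(g_u'f^nx)\,dx\\&=\int F(b_{cu}^{-1}z)H(\Phi^n(b_s)f^nz)\,dz\approx\int F\cdot H\circ f^n .\end{aligned}$$
Average over $g$ and $g'$ against a smooth probability bump of radius $c_0\eta$. This replaces $F,H$ on the left by functions with the same integrals, whose $C^r$ norms are at most $C\eta^{-r-\dim G}$ times those integrals. Now apply (1). ∎

Let $\psi$ be smooth. To prove differentiability of $P(\varphi+t\psi)$, we may assume $1\le\psi\le2$. The estimates below are uniform for the potentials $\phi=\varphi+t\psi-\min(\varphi+t\psi)$ with $t$ small. These satisfy $0\le\phi<\delta\alpha$.

**Decoupling.** For large $N$ put
$$\eta=N^{-\dim G-4/\alpha},\qquad L=\lceil C_3\alpha^{-1}\log N\rceil.$$
Choose $C_3$, depending only on $f$, so that $\eta^{-C_2}e^{-cL}\le N^{-3}$. Set $\delta=1/(8C_3)$. For a block $J$ of $L$ consecutive times, define
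$$W_J=\exp\sum_{n\in J}\phi\circ f^n\in[1,N^{1/4}],\qquad V_J=W_J-\tfrac12.$$
A *weight* is a product of factors $e^{\phi\circ f^n}$ and $V_J$, using disjoint sets of times in $[0,N)$, and at most one further factor $\psi\circ f^n$ with $0\le n<N$.

Centre growth is polynomial. So a displacement of size $\eta$ along $\mathfrak g^{cs}$ stays $O(N^{-4/\alpha})$ for $N$ forward steps, and the same holds backwards along $\mathfrak g^{cu}$. Also, $s\mapsto\log(e^s-\frac12)$ is $2$-Lipschitz on $[0,\infty)$.

Suppose a weight $F$ uses only times $\le n_0$, and a weight $H$ only times $\ge n_0+L$. Then Lemma 7 applies to $F\circ f^{-n_0}$ and $H\circ f^{-n_0-L}$ with $\varepsilon=O(N^{-3})$. It gives
$$\int FH=(1+O(N^{-3}))\int F\int H.\tag{10}$$

**A variance bound.** Let $\mu_N=e^{S_N\phi}dx/I_N(\phi)$. Take $0\le i<j<N$ with $j-i>\sqrt N$. Starting at $i+1$, place $q=\lfloor(j-i-1)/L\rfloor$ consecutive blocks $J_1,\dots,J_q$. Put $F_0=e^{S_{i+1}\phi}$ and
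$$\mathcal F_1=\{F_0,\ F_0\cdot\psi\circ f^i\},\qquad\mathcal F_{b+1}=\mathcal F_b\cup V_{J_b}\mathcal F_b.$$
For $1\le b\le q+1$ and $F\in\mathcal F_b$, define
$$H_b=\exp\sum_{n=i+1+(b-1)L}^{N-1}\phi\circ f^n,\qquad R_b(F)=\frac{\int FH_b\cdot\psi\circ f^j}{\int FH_b}.$$
For $b\le q$ we have $H_b=(\frac12+V_{J_b})H_{b+1}$. Hence
$$R_b(F)=\tau R_{b+1}(F)+(1-\tau)R_{b+1}(V_{J_b}F)$$
for some $\tau=\tau(b,F)\in[\frac12N^{-1/4},\frac12]$. By (10), $R_{b+1}(F)$ is independent of $F\in\mathcal F_b$ up to $O(N^{-3})$. Therefore
$$\operatorname{osc}_{\mathcal F_b}R_b\le(1-\tfrac12N^{-1/4})\operatorname{osc}_{\mathcal F_{b+1}}R_{b+1}+O(N^{-3}).$$
Since $q\ge c\sqrt N/\log N$, we get $\operatorname{osc}_{\mathcal F_1}R_1=O(N^{-2})$. Consequently
$$\operatorname{Cov}_{\mu_N}(\psi\circ f^i,\psi\circ f^j)=\mu_N(\psi\circ f^i)\big(R_1(F_0\cdot\psi\circ f^i)-R_1(F_0)\big)=O(N^{-2}).$$
Bounding the covariances with $|j-i|\le\sqrt N$ trivially, we obtain
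$$\operatorname{Var}_{\mu_N}(S_N\psi)=O(N^{3/2}).\tag{11}$$

**Differentiability.** Let $Q_N(t)=\frac1N\log I_N(\varphi+t\psi)$. By (11), $Q_N''(t)=O(\sqrt N)$ for small $t$.

Deleting $L$ terms of a Birkhoff sum changes it by $O(\log N)$. Deleting a middle block and applying (10) with $N=2n$ gives
$$|\log I_{2n}(\phi)-2\log I_n(\phi)|=O(\log n).$$
The left side is unchanged when a constant is added to $\phi$, so $|Q_{2n}-Q_n|=O(n^{-1}\log n)$. Summing over $n=N,2N,4N,\dots$ and using Lemma 1(a),
$$P(\varphi+t\psi)-P(0)=Q_N(t)+O(N^{-1}\log N).$$
For $t=N^{-3/4}$, it follows that
$$P(\varphi+t\psi)+P(\varphi-t\psi)-2P(\varphi)=O\big(t^2\sqrt N+N^{-1}\log N\big)=o(t).$$
Pressure is convex, so its one-sided derivatives at $0$ agree. Lemma 1(b) completes the proof. ∎
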